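\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\g}{\gamma}
\newcommand{\del}{\partial}
\newcommand{\SD}{\mathfrak{S}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\Fold}{\mathcal{C}}
\newcommand{\CP}{\mathbb{C}P^2}
\newcommand{\CPbar}{\overline{\mathbb{C}P^2}}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\PD}{PD}

\begin{document}

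\title{On genus two surface diagrams and elliptic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{4-manifolds, simple wrinkled fibration, surface diagram, Seiberg--Witten invariant, elliptic surface, K3 surface}

\begin{abstract}
We classify, up to diffeomorphism, the simply connected 4-manifolds with $b^+>1$ and an odd Seiberg--Witten invariant which admit a \emph{simple wrinkled fibration} of genus two. They are the elliptic surfaces $E(n)$ and their blow-ups. In particular, a homotopy K3 surface is standard if and only if it has a \emph{surface diagram} of genus two. The proof has two main steps. In any genus, we show that a basic class which is extremal on a homologically essential fiber forces the curves of the diagram to lift to a \emph{star} of pairwise crossing lines in the hyperbolic plane. In genus two, we use such a star to trade all folds and cusps for a genus one Lefschetz fibration and some blow-ups.
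\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Williams~\cite{Wil1}, every closed, oriented 4-manifold maps to the 2-sphere with a single embedded circle of indefinite folds and cusps as its critical image. Such a \emph{simple wrinkled fibration} is recorded by a \emph{surface diagram}, a cyclic sequence of curves on a closed surface in which consecutive curves meet once. Ever since broken fibrations were introduced in~\cite{ADK}, the hope has been that descriptions of this kind would give access to smooth structures, and to the Seiberg--Witten invariants in particular~\cite{Per,Lek,Wil2}.

This paper builds on the work of Behrens~\cite{Beh}, who showed that the manifolds with diagrams of genus one are the sums $k(S^2\times S^2)$ and $m\CP\#n\CPbar$ with $k,m,n\geq1$. Broken Lefschetz fibrations of genus one were studied in~\cite{BK,Hay}, and Baykur~\cite{Bay} deduced that many exotic 4-manifolds do not carry them. Behrens suggested that simple wrinkled fibrations of genus~$g$ should behave like Lefschetz fibrations of genus~$g-1$, and singled out genus two as the case in which a classification might still be within reach~\cite[Section~7.2]{Beh}. The difficulty is that there are very many diagrams of genus two. Non-consecutive curves may intersect in arbitrarily complicated ways, and the condition for describing a closed manifold is only homological.

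Our main result confirms the analogy for manifolds that are detected by Seiberg--Witten theory. It is the counterpart of the classification of genus one Lefschetz fibrations by Kas and Moishezon~\cite{Moi,GS}. As usual, $E(n)$ denotes the simply connected elliptic surface without multiple fibers that has Euler characteristic~$12n$.

\begin{theorem}\label{T:main}
Let $X$ be a closed, oriented, simply connected 4-manifold with $b^+>1$ which has an odd Seiberg--Witten invariant. Then $X$ admits a simple wrinkled fibration of genus two over $S^2$ if and only if it is diffeomorphic to $E(n)\#k\CPbar$ for some $n\geq2$ and $k\geq0$.
\end{theorem}

An odd invariant exists if $X$ is symplectic~\cite{Tau1}, and also for the non-symplectic manifolds obtained from $E(n)$ by knot surgery~\cite{FS}. Thus no simply connected surface of general type with $b^+>1$ has a diagram of genus two. By a theorem of Morgan and Szab\'o~\cite{MSz}, the hypothesis also holds for \emph{every} smooth structure on the K3 surface. We obtain a characterization of the standard one.

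\begin{corollary}\label{T:K3}
A smooth 4-manifold homeomorphic to the K3 surface is diffeomorphic to it if and only if it has a surface diagram of genus two.
\end{corollary}

The paper is organized along the steps of the proof. Section~\ref{S:prelim} collects background material. In Section~\ref{S:stars} we lift a diagram $(\Sigma;\g_1,\dots,\g_c)$ to the hyperbolic plane. A \emph{star} is a choice of one geodesic lift of each curve such that the endpoints appear on the circle at infinity in the clockwise order $1,\dots,c,1,\dots,c$. We relate stars to sections that are bounded by the critical circle. In Section~\ref{S:SW} we obtain such sections from a theorem of Taubes~\cite{Tau2}. This gives a constraint, valid in all genera, that can be read off from the diagram.

\begin{theorem}\label{T:SW to star}
Let $X\to S^2$ be a simple wrinkled fibration of genus $g\geq2$ on a closed 4-manifold with $b^+>1$, and suppose that the lower genus fiber $F$ is nonzero in $H_2(X;\Q)$. If some Seiberg--Witten basic class $K$ satisfies $|\langle K,F\rangle|\geq2g-4$, then the surface diagram has a star.
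\end{theorem}

In genus two the inequality holds for every basic class. Section~\ref{S:genus two} shows that in this case a star has strong consequences for the manifold $Z_\SD$ that the diagram describes over the disk.

\begin{theorem}\label{T:star to elliptic}
If a surface diagram $\SD$ of genus two has a star, then $Z_\SD\cong Z'\#k\CPbar$ for some $k\geq0$, where $Z'$ is a relatively minimal genus one Lefschetz fibration over the disk with the same boundary fibration as $Z_\SD$.
\end{theorem}

Together, these theorems settle the case of homologically essential fibers, with no assumption on the fundamental group or on parity. In Section~\ref{S:classification} we exclude null-homologous fibers and finish the proof of Theorem~\ref{T:main}. We do not classify the genus two manifolds with vanishing invariants or with $b^+\leq1$. These cases are discussed in Section~\ref{S:remarks}.

Several ideas in the proof have a history. Sections with boundary on the fold vanishing cycles underlie the invariants of Perutz~\cite{Per}, and polygons with sides on a surface diagram were studied by Williams~\cite{Wil2}. The relation between sections and the circle at infinity is taken from Smith~\cite{Smi}. Our use of holomorphic spheres to lower the degree of a braided surface is modeled on Orevkov's work on quasipositive braids~\cite{Ore}.

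\subsection*{Conventions}
Manifolds are smooth and oriented, and diffeomorphisms preserve orientations. Homology has integral coefficients unless others are indicated. We write $\tau_a$ for the right-handed Dehn twist about a curve~$a$. The expected dimension of a spin$^c$ structure $\spc$ on a closed 4-manifold is
\[
d(\spc)=\tfrac14\big(c_1(\spc)^2-2\chi-3\sigma\big).
\]
By an \emph{odd Seiberg--Witten invariant} we mean an odd value $\SW(\spc)$ with $d(\spc)=0$.

\section{Preliminaries}\label{S:prelim}

\subsection{Surface diagrams and broken fibrations}\label{S:model}

A \emph{simple wrinkled fibration} $X\to S^2$ is a surjective map with connected fibers whose critical locus is a single circle of indefinite folds and cusps. The map is required to be injective on this circle and to have at least one cusp. The regular fibers have genus~$g$ on one side of the critical image and genus $g-1$ on the other. We call $g$ the \emph{genus} and denote fibers of the two kinds by $\Sigma$ and~$F$. We always assume that $g\geq2$.

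The vanishing cycles of the fold arcs, listed counterclockwise, form the \emph{surface diagram} $\SD=(\Sigma;\g_1,\dots,\g_c)$. Indices are read modulo~$c$, and $\g_i$ meets $\g_{i+1}$ transversely in a single point~$p_i$. Every such diagram determines a fibration $Z=Z_\SD\to\hat D$ over a disk. If the diagram comes from~$X$, then $Z=X\setminus\nu F$ \cite[Section~4]{Beh}. We fix a hyperbolic metric on $\Sigma$ and represent all curves by geodesics.

Unsinking the cusps~\cite{Lek} produces a broken Lefschetz fibration $f$ on the same manifold, and changes nothing near the boundary of~$Z$. It has one circle $\Fold$ of folds, and $c$ Lefschetz points on the higher genus side with vanishing cycles $\lambda_i=\tau_{\g_i}(\g_{i+1})$. The twist $\tau_i=\tau_{\lambda_i}$ takes $\g_i$ to a curve isotopic to $\g_{i+1}$ \cite[Sections~4.1 and~4.3]{Beh}. All vanishing cycles are non-separating. Near $\Fold$ the map is
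\begin{equation}\label{E:fold}
f(t,x_1,x_2,x_3)=(t,h),\qquad h=x_1^2+x_2^2-2x_3^2,
\end{equation}
on the mapping torus of a rotation of the 3-ball that preserves~$h$.

Let $D\subset\hat D$ be a closed disk, slightly smaller than the higher genus region, which contains the Lefschetz values $z_1,\dots,z_c$. Put $W=f^{-1}(D)$. The fold vanishing cycles $\{x_3=0\}$ form a circle bundle $Q\subset\del W$ over $\del D$, and $Z$ is obtained from $W$ by attaching a round 2-handle along~$Q$.

We use the following model for $(W,Q)$. Cut $D\times\Sigma$ along short disjoint slits from the points $z_i$ to $\del D$. Reglue so that crossing the $i$-th slit counterclockwise applies~$\tau_i$, and insert the Lefschetz singularities. The twist $\tau_i$ is supported in a thin annulus around~$\lambda_i$, and outside this annulus the product structure extends across the slit and across~$z_i$. Between the slits $i$ and $i+1$, the bundle $Q$ first follows a quick isotopy from $\tau_i(\g_i)$ to $\g_{i+1}$ and is then constant. The choice of this isotopy is irrelevant, because the curves in an essential isotopy class on $\Sigma$ form a contractible space.

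\subsection{The hyperelliptic involution}\label{S:involution}

A properly embedded surface in $D\times S^2$ is \emph{positively braided} if its projection to $D$ is a branched covering whose branch points lie in distinct interior fibers and are modeled on $\{z=v^2\}$. Here $z$ and $v$ are oriented coordinates on the base and the fiber. The double cover branched along such a surface of degree $2g+2$ is a Lefschetz fibration of genus~$g$. For $g\geq1$ its vanishing cycles are non-separating.

Now suppose that $\Sigma$ has genus two. Its hyperelliptic involution $\iota$ is an isometry with six fixed points. It preserves each non-separating simple geodesic, which therefore covers an arc between two of the branch points in $\Sigma/\iota=S^2$~\cite{FM}. The arcs covered by $\g_i$, $\g_{i+1}$ and $\lambda_i$ form a triangle. Hence $p_i$ is a fixed point that does not lie on~$\lambda_i$. We may choose $\tau_i$ to commute with $\iota$ and to be the identity near~$p_i$. We may also choose the isotopy from $\tau_i(\g_i)$ to $\g_{i+1}$ through invariant curves containing~$p_i$.

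Thus $\iota$ acts on $(W,Q)$, and $W$ is the double cover of $D\times S^2$ branched along a positively braided surface $B$ of degree six, as in~\cite{Ful,ST}. The involution extends over the round handle, where it is modeled on $(x_1,x_2,x_3)\mapsto(x_1,-x_2,-x_3)$; compare~\cite{HS}. So $Z$ is a double cover of $\hat D\times S^2$. Its branch surface $\hat B$ is obtained from $B$ as follows. Over the collar $\hat D\setminus D$, four of the six sheets continue to the boundary. The other two are joined by a \emph{band}, a pushed-out copy of the family of arcs $Q/\iota$. In particular,
\begin{equation}\label{E:invariant}
H_2(Z;\Q)^\iota\cong H_2(\hat D\times S^2;\Q)\quad\text{is spanned by }[F].
\end{equation}
We do not claim that $\iota$ extends to a closed manifold obtained from~$Z$.

\subsection{Seiberg--Witten invariants}

We need three results from gauge theory. The first concerns a self-dual harmonic form $\omega$ which vanishes transversely along a 1-manifold~$\Fold$. Together with the metric, $\omega$ defines an almost complex structure $J$ on $X\setminus\Fold$.

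\begin{theorem}[Taubes {\cite[Theorem~2.2]{Tau2}}]\label{T:Taubes}
Suppose that $b^+(X)>1$ and $\SW(\spc)\neq0$. Then there is a closed $J$-holomorphic subvariety of $X\setminus\Fold$ of finite $\omega$-area, with irreducible components $V_a$, and there are integers $m_a>0$, such that $V=\sum m_aV_a$ satisfies
\[
2\PD[V]=c_1(\spc)-c_1(J)\in H^2(X\setminus\Fold).
\]
\end{theorem}

Next, let $Z$ be a compact 4-manifold with boundary $T^3$ and $b^+(Z)>1$. For a primitive class $\mu\in H_1(T^3)$, let $Z(\mu)$ be the result of attaching $T^2\times D^2$ with meridian~$\mu$. Fix a spin$^c$ structure on $Z$ whose Chern class vanishes on the boundary. Let $\SW(Z,\mu)$ be the sum of the invariants of all its extensions to~$Z(\mu)$. These extensions have the same expected dimension for all~$\mu$.

\begin{theorem}[Morgan--Mrowka--Szab\'o \cite{MMS}]\label{T:MMS}
The function $\mu\mapsto\SW(Z,\mu)$ is the restriction of a linear function on $H_1(T^3)$.
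\end{theorem}

We only use this modulo two, so the choice of homology orientations does not matter. The last result is a special case of Baraglia's localization formula.

\begin{theorem}[Baraglia \cite{Bar}]\label{T:parity}
Let $Y$ be a closed 4-manifold with $H_1(Y)=0$ and $b^+>1$. Suppose that $Y$ has an involution which acts as $-1$ on $H^2(Y)$ and has a non-isolated fixed point. Then $Y$ has no odd Seiberg--Witten invariant.
\end{theorem}

The reason is as follows. For an invariant metric and an anti-invariant perturbation, the involution combines with charge conjugation to act on the moduli space of any~$\spc$. The fixed points solve the real Seiberg--Witten equations of~\cite{TW}. If $d(\spc)=0$, these equations have expected dimension
\[
\tfrac18\big(c_1(\spc)^2-\sigma\big)-b^+=\tfrac12(1-b^+)<0.
\]
So the action is generically free and the solutions come in pairs.

\subsection{Holomorphic spheres}

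We use positivity of intersections freely, together with two standard facts about an almost complex structure $J$ on $S^2\times S^2$. The first is the usual Thurston--Gompf argument \cite[Section~10.2]{GS}. For the second see~\cite{Gro,McD}.

\begin{enumerate}
\item[(H1)] Suppose that the fibers of one of the projections are $J$-holomorphic, and that $J$ induces the standard orientations on their tangent and normal spaces. Then $J$ is tamed by a product form that gives the base a large area.
\item[(H2)] Suppose that $J$ is tamed by a product form. Then every point lies on a stable $J$-curve of genus zero in the class of a given factor. If all curves in this class are irreducible, then they are the fibers of a smooth $S^2$-bundle over~$S^2$.
\end{enumerate}

\section{Stars and membranes}\label{S:stars}

We identify the circle at infinity of $\Hyp=\tilde\Sigma$ with $\R/\Z$, in such a way that the positive direction is \emph{clockwise}.

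\begin{definition}
A \emph{polygon} for $\SD$ is a sequence of geodesic lines $L_1,\dots,L_c\subset\Hyp$ such that $L_i$ is a lift of $\g_i$ and crosses $L_{i+1}$, where $L_{c+1}=L_1$. It is a \emph{star} if the endpoints of the lines $L_i$ can be represented by real numbers $e_i,e_i'$ with
\[
e_1<\dots<e_c<e_1'<\dots<e_c'<e_1+1.
\]
\end{definition}

\begin{remark}\label{R:finite}
The existence of a star does not depend on the metric, and it can be decided by a finite search. Indeed, any two lines of a star cross, and only finitely many angles can occur. A hyperbolic triangle is determined by its angles, so every line of the star passes within a bounded distance of $L_1\cap L_2$. Note also that a diagram has no star if two of its curves can be made disjoint.
\end{remark}

The four-dimensional counterpart of a polygon is the following.

\begin{definition}
A \emph{membrane} is a smooth section $s\colon D\to W$ with $s(\del D)\subset Q$. Trivialize the vertical tangent bundle along $s$ over all of~$D$. The \emph{twisting number} $r(s)$ is the number of clockwise half turns that the tangent line of the vanishing cycle makes along $s(\del D)$, as $\del D$ is traversed counterclockwise.
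\end{definition}

Adding radial segments in the planes $\{x_3=0\}$ of~\eqref{E:fold} extends a membrane to an embedded disk $S\subset Z$ with $\del S=\Fold$.

\begin{lemma}\label{T:twisting}
Every membrane satisfies $r(s)\geq1$. If there is a membrane with $r(s)=1$, then $\SD$ has a star.
\end{lemma}

\begin{proof}
A section avoids the critical points. After a homotopy we may therefore assume that $s$ is constant near each $z_i$, with value outside the support of~$\tau_i$. On the disk cut along the slits, $s$ is a map to~$\Sigma$, and we lift it to a map $\tilde s$ to~$\Hyp$. The values of $\tilde s$ on the two sides of the $i$-th slit differ by the lift $\tilde\tau_i$ of $\tau_i$ that fixes $\tilde s(z_i)$.

This lift is the identity on one complementary region of the lifted twisting annuli. A ray that leaves this region is turned to the right. So the action of $\tilde\tau_i$ at infinity has fixed points and moves all other points clockwise; see~\cite{Smi}. In other words, it is covered by an increasing homeomorphism $\hat\tau_i$ of $\R$ which has fixed points and satisfies $\hat\tau_i(e)\geq e$ for all~$e$.

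The boundary values of $\tilde s$ single out lifts $L_1,\dots,L_c,L_{c+1}=L_1$ of the curves~$\g_i$, and $\tilde\tau_i$ takes the endpoints of $L_i$ to those of $L_{i+1}$. Represent the endpoints of $L_1$ by $e_1<e_1'<e_1+1$ and put
\begin{equation}\label{E:endpoints}
e_{i+1}=\hat\tau_i(e_i),\qquad e'_{i+1}=\hat\tau_i(e'_i).
\end{equation}
Then $e_{c+1}$ is the $r$-th successor of $e_1$ in the discrete set $\{e_1,e_1'\}+\Z$, for some $r\geq0$.

We claim that $r=r(s)$. Choose a family of hyperbolic metrics on the regular fibers. Geodesic rays from $s(z)$ identify the vertical unit circle at $s(z)$ with the circle at infinity. Around~$z_i$ we take metrics that are constant outside the twisting annulus. A ray that avoids this annulus then has constant direction and constant endpoint. Hence, in a trivialization that extends over~$z_i$, the holonomy of the circle at infinity is the lift with fixed points, which is~$\hat\tau_i$. Over $\del D$ we take metrics for which the circles of $Q$ are geodesics. Their tangent directions then correspond to the endpoints~\eqref{E:endpoints}, and the claim follows.

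The sequences $e_i$ and $e_i'$ are strictly increasing, because lifts of the distinct closed geodesics $\g_i$ and $\g_{i+1}$ have no common endpoint. So $r\geq1$. If $r=1$, then $e_{c+1}=e_1'$ and $e'_{c+1}=e_1+1$, and the lines $L_i$ form a star.
\end{proof}

We need the converse construction only in genus two. Given a polygon, choose a map $\psi\colon D\to\Hyp$ which is constant with value $L_i\cap L_{i+1}$ near the $i$-th slit and the adjacent isotopy, and which sends the boundary arc between the slits $i-1$ and $i$ into~$L_i$. The corner $L_i\cap L_{i+1}$ covers~$p_i$. By the choices made in Section~\ref{S:involution}, $\psi$ therefore descends to a membrane.

\begin{lemma}\label{T:polygons}
For the membrane of a polygon, $e_{i+1}$ is the first endpoint of $L_{i+1}$ after~$e_i$. In particular, the membrane of a star has twisting number one.
\end{lemma}

\begin{proof}
The endpoints of $L_i$ and $L_{i+1}$ alternate. If the assertion failed, we would have $\hat\tau_i(e_i)>e_i'$ and $\hat\tau_i(e_i')>e_i+1$. Then $\hat\tau_i$ would have no fixed point.
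\end{proof}

We return to arbitrary genus and assume that $Z$ closes off to $f\colon X\to S^2$. Up to homotopy, there is a unique almost complex structure $J$ on $X\setminus\Fold$ which is standard near the Lefschetz points and makes the oriented fibers holomorphic. The disk $S$ of a membrane contains $\Fold$ and has a ball as a neighborhood. So the spin$^c$ structure of $J$ on $X\setminus S$ extends uniquely to a spin$^c$ structure $\spc_S$ on~$X$.

\begin{proposition}\label{T:index}
For every membrane we have $d(\spc_S)=1-r(s)$.
\end{proposition}

\begin{proof}
The number $d(\spc_S)$ is the obstruction in $\pi_3(S^2)\cong\Z$ to extending $J$ over a ball around~$S$. It therefore depends only on the germ of $f$ along~$S$.

We first show that this germ is determined by $r=r(s)$. After a $t$-dependent rotation of the $(x_1,x_2)$-plane in~\eqref{E:fold}, the disk $S$ is given near $\Fold$ by $x_2=x_3=0$ and $x_1\geq0$. The gluing map of the mapping torus then fixes the $x_1$-axis, and it acts on $(x_2,x_3)$ by~$(-1)^r$. For two membranes with the same twisting number, possibly in different fibrations, these coordinates identify neighborhoods of the fold circles. Along $S$ the vanishing cycles are tangent to the $x_2$-direction. Since the twisting numbers agree, the resulting identification of vertical tangent bundles extends over the disks. Fiberwise tubular neighborhoods now identify the two germs.

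So it suffices to compute one example for each $r\geq1$. Consider the genus two diagram $(a,b,\dots,a,b)$ of length~$2r$, where $a$ and $b$ meet once. It arises from a birth on $T^2\times S^2$ followed by $r-1$ sum stabilizations. By \cite[Proposition~5.2]{Beh} it closes off to
\[
(T^2\times S^2)\#(r-1)(S^2\times S^2),
\]
which has $\chi=2r-2$ and $\sigma=0$. Take the constant membrane at $a\cap b$. Its polygon alternates between two lines, so it has twisting number~$r$ by Lemma~\ref{T:polygons}. It is fixed by~$\iota$, so $c_1(\spc_S)|_Z$ is $\iota$-invariant. This class takes the value $\chi(T^2)=0$ on~$F$, and hence vanishes rationally by~\eqref{E:invariant}. Thus $c_1(\spc_S)$ is rationally a multiple of $\PD[F]$ and has square zero. We get $d(\spc_S)=-\frac12(2r-2)=1-r$.
\end{proof}

\section{From basic classes to stars}\label{S:SW}

We now prove Theorem~\ref{T:SW to star}. First we put the fibration into the setting of Taubes' theorem.

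\begin{lemma}\label{T:metric}
Suppose that $[F]\neq0$ in $H_2(X;\Q)$. Then $X$ has a metric and a self-dual harmonic form, vanishing transversely and exactly along~$\Fold$, such that all fibers of $f$ are $J$-holomorphic away from~$\Fold$.
\end{lemma}

\begin{proof}
All fibers are irreducible and homologous to~$F$, so some cohomology class is positive on all of them. The construction in the proof of \cite[Theorem~3]{ADK} then gives a closed form $\omega=\eta+\kappa f^*\omega_{S^2}$, with $\kappa$ large, which is symplectic away from $\Fold$ and positive on the fibers. The form $\eta$ is the standard K\"ahler form near the Lefschetz points. Near $\Fold$ we have, up to a constant factor,
\[
\omega=\kappa\,dt\wedge dh+*_3\,dh
\]
in the coordinates~\eqref{E:fold}. This form vanishes transversely. It is self-dual for the flat metric $\kappa^2dt^2+\sum dx_i^2$, and the corresponding $J$ preserves the tangent planes of the fibers.

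Use this $J$ near $\Fold$ and the standard complex structure near the Lefschetz points. Extend it by choosing compatible complex structures on the vertical plane field and on its $\omega$-orthogonal complement. The conformal class of $\omega(\cdot,J\cdot)$ is that of the flat metric near~$\Fold$, so it contains a smooth metric on~$X$. For this metric $\omega$ is self-dual, and it is harmonic because it is closed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:SW to star}]
After conjugation if necessary, there is a spin$^c$ structure with $\SW(\spc)\neq0$ and $\langle c_1(\spc),F\rangle\leq4-2g=\chi(F)$. Let $V$ be the curve given by Lemma~\ref{T:metric} and Theorem~\ref{T:Taubes}. On a regular fiber, $c_1(J)$ evaluates to the Euler characteristic. Therefore
\[
2\,V\cdot F=\langle c_1(\spc),F\rangle-\chi(F)\leq0
\quad\text{and}\quad
V\cdot\Sigma=V\cdot F+1 .
\]
By positivity of intersections, $V\cdot F=0$ and $V\cdot\Sigma=1$.

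A component of $V$ that lies in a fiber is the whole fiber, except for a point of~$\Fold$. There are finitely many such components, since the area is finite. Let $j\geq0$ be their total multiplicity, and let $V'$ be the rest of~$V$.

The curve $V'$ meets every fiber in isolated points of positive multiplicity, and such points persist in nearby fibers. It misses the lower genus fibers, and so it also misses the fibers over $f(\Fold)$. It meets every fiber over the open higher genus disk exactly once, transversely and at a regular point of~$f$. Thus $V'$ is a smooth section over this open disk.

As $V'$ is closed in $X\setminus\Fold$, the section approaches $\Fold$ when the base point approaches $f(\Fold)$. Near~$\Fold$, the region $\{h>0\}$ deformation retracts fiberwise to its intersection with $\{x_3=0\}$. Hence $V'$ is homologous, relative to~$\Fold$, to the disk $S$ of a membrane~$s$.

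We restrict the formula in Theorem~\ref{T:Taubes} to $X\setminus S$ and find that $c_1(\spc)=c_1(\spc_S)+2j\PD[F]$. Proposition~\ref{T:index} now gives
\[
0\leq d(\spc)=d(\spc_S)+j\chi(F)=1-r(s)+j\chi(F).
\]
Since $\chi(F)\leq0$, we have $r(s)\leq1$, and Lemma~\ref{T:twisting} provides a star.
\end{proof}

\section{Genus two diagrams with a star}\label{S:genus two}

In this section we prove Theorem~\ref{T:star to elliptic}. Let $\SD$ be a genus two diagram with a star. The plan is to find a 3-sphere in $\hat D\times S^2$ which meets the branch surface in an unknot and separates the band from the other four sheets. This splits $Z$ as a connected sum, and we then identify the two summands.

Let $R\subset W$ be the fixed surface of~$\iota$. Let $N\subset\del W$ be an $\iota$-invariant bundle of thin annuli around~$Q$. Then $N/\iota$ is a bundle of disks over $\del D$, each of which contains two points of~$B$.

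\subsection{A positive section}

\begin{lemma}\label{T:positive}
There is a section $s\colon D\to W$ with boundary in $\operatorname{int}N\setminus R$ which meets $R$ only transversely and positively. It is homotopic, through sections with boundary in~$N$, to a membrane with twisting number one.
\end{lemma}

\begin{proof}
For $2\leq j<c$, consider the triangle whose sides lie, in this order, on the lines $L_1$, $L_j$ and $L_{j+1}$ of the star. In the Klein model the directions of these lines turn clockwise through a total angle less than~$\pi$. So the triangle is either a point or is traversed counterclockwise.

The triangles with indices $j$ and $j+1$ have the common vertex $L_1\cap L_{j+1}$. Join them at these vertices to form a chain. The boundary of the chain runs along $L_1,L_2,\dots,L_c$ in this order. Collapsing $D$ onto the chain gives a map $\psi\colon D\to\Hyp$ as in Section~\ref{S:stars}, which is an orientation preserving local diffeomorphism wherever its value is not on one of the lines. For $c=2$ we take $\psi$ to be constant. By Lemma~\ref{T:polygons} the resulting membrane has twisting number one.

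Now compose $\psi$ with a generic isometry close to the identity, so that the images of the lines avoid all lifts of fixed points of~$\iota$. Near the slits the new section is constant and disjoint from~$R$. Elsewhere $R$ consists of the six constant sections at the fixed points. The sign of an intersection with one of them is the sign of the Jacobian of~$\psi$, which is positive.
\end{proof}

Let $m$ be the number of intersection points of $s$ and~$R$, and let $A\subset D\times S^2$ be the image of~$s$. We identify $D$ with the unit disk. After a local isotopy, $s$ is given near each intersection point by $\xi=z-z_0$, where $\xi$ is a fiber coordinate in which the covering is $v=\xi^2$. So $A$ meets $B$ in $m$ tangencies of the form
\begin{equation}\label{E:tangency}
A=\{v=(z-z_0)^2\},\qquad B=\{v=0\}.
\end{equation}
We change the trivialization of $D\times S^2$ so that, in terms of the fiber coordinate $u\in\C\cup\{\infty\}$,
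\[
A=\{u=0\}\quad\text{and}\quad N/\iota=\del D\times\{|u|\leq1\}.
\]
The torus $T=\del D\times\{|u|=1\}$ is disjoint from $A$ and~$B$.

\begin{lemma}\label{T:degree one}
The section $\{u=1\}$ has intersection number one with~$B$.
\end{lemma}

\begin{proof}
Over a point of $\del D$, let $q_1$ and $q_2$ be the two points of $B$ with $|u|<1$. Let $\ell$ be the winding number of $q_1q_2$ along~$\del D$. The total winding number of these two strands is $\ell$ around $u=0$ and zero around $u=1$. Since $A\cdot B=2m$, moving the constant section from $0$ to $1$ shows that the number we want is $2m-\ell$.

The arcs $Q/\iota$ can be isotoped to the straight segments from $q_1$ to~$q_2$. The ellipses with foci $q_1$ and $q_2$ then lift to a vertical line field on $N$ that is tangent to~$Q$. By Lemma~\ref{T:positive}, this line field makes $-1$ counterclockwise half turns along $s(\del D)$.

Downstairs, the normal line of the ellipse through $u=0$ has argument $\frac12\arg(q_1q_2)$. So the line field makes $\ell$ half turns along~$\del A$. The vertical differential of the covering along $s$ has $m$ positive simple zeros, each of which adds two half turns. Hence $\ell=2m-1$.
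\end{proof}

\subsection{Splitting the branch surface}

The next step makes this algebraic intersection number geometric, for a whole circle of sections at once.

\begin{proposition}\label{T:tube}
The fiber coordinate can be changed, without changing the description of $N/\iota$, so that the following hold.
\begin{enumerate}
\item Each disk $D\times\{u\}$ with $|u|=1$ meets $B$ transversely in exactly one point, and $A\subset\{|u|<1\}$.
\item There is an almost complex structure $J$ on $S^2\times S^2\supset D\times S^2$ for which $A$, $B$ and the fibers of both projections are holomorphic, with their given orientations.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: The almost complex structure.}
By a small fiberwise isotopy near $\del D$, make $\del B$ real analytic and make $B$ holomorphic in the coordinates $(z,u)$ over a thin collar. Let $J$ be standard over this collar. Near the branch points of $B$ and the tangencies~\eqref{E:tangency}, let $J$ be given by the local models. Elsewhere $A\cup B$ is an embedded surface transverse to the fibers. We extend $J$ by choosing complex structures on the fibers and a horizontal distribution tangent to $A\cup B$. Then $A$, $B$ and the projection to $D$ are holomorphic.

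The involution
\[
\rho(z,u)=(1/\bar z,1/\bar u)
\]
of $S^2\times S^2$ has fixed set~$T$. Since $J$ is standard over the collar, it extends smoothly to $S^2\times S^2$ so that $\rho$ is antiholomorphic. By (H1) it is tamed by a product form. Let $H$ and $\Phi$ be the classes of $\{u=\mathrm{const}\}$ and $\{z=\mathrm{const}\}$.

\smallskip
\textit{Step 2: Invariant sections.}
Let $E$ be a $\rho$-invariant $J$-holomorphic section with $E\cdot E\leq0$. Its half $E_D$ over $D$ has boundary on~$T$. In $H_2(D\times S^2,T)$ we can write
\[
[E_D]=[D\times\{1\}]+\alpha\,[\{|u|\leq1\}]+\beta\,[\{|u|\geq1\}],
\]
where the last two disks are the hemispheres of a fiber over~$\del D$. They contain two and four points of~$B$, respectively. We have $[E]=H+(\alpha+\beta)\Phi$. Positivity of intersections and Lemma~\ref{T:degree one} give
\[
\alpha+\beta\leq0,\qquad E_D\cdot A=\alpha\geq0,\qquad E_D\cdot B=1+2\alpha+4\beta\geq0.
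\]
The only integral solution is $\alpha=\beta=0$. So $E\cdot E=0$, the disk $E_D$ misses~$A$, and it meets $B$ transversely in exactly one point.

\smallskip
\textit{Step 3: The new coordinate.}
A stable curve in the class $H$ consists of a section and some fibers. If it were reducible, the section would have negative square. Its image under $\rho$ would be a $J$-curve in the same class, and would therefore coincide with it. This contradicts Step~2. By (H2), the curves in the class $H$ are the fibers of a smooth fibration, and they are sections of the projection to~$z$.

We take as the new coordinate $u$ the projection along these curves to the fiber over $z=1$. The unique curve through a point of $T$ is $\rho$-invariant. Hence the curves with $|u|=1$ are invariant, and over $\del D$ they sweep out~$T$. Assertion~(1) now follows from Step~2.
\end{proof}

From now on we use this coordinate, and we extend it over the collar $\hat D\setminus D$ so that the band lies in $\{|u|<1\}$ and the other four sheets lie in $\{|u|>1\}$. Near $|u|=1$ the surface $B$ is a graph $z=\varphi(u)$. Extend $\varphi$ to a smooth map $S^2\to\operatorname{int}D$ with graph~$G$, and put
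\begin{align*}
B_{\mathrm{out}}&=(B\cap\{|u|\geq1\})\cup(G\cap\{|u|\leq1\}),\\
B_{\mathrm{in}}&=(B\cap\{|u|\leq1\})\cup(G\cap\{|u|\geq1\}).
\end{align*}
These are smoothly embedded surfaces of degrees four and two over~$D$. Extend the first by the four sheets over the collar and the second by the band. Let $Z_{\mathrm{out}}$ and $Z_{\mathrm{in}}$ be the double covers of $\hat D\times S^2$ branched along the extended surfaces.

\begin{lemma}\label{T:sum}
There is a closed 4-manifold $Y$ such that
\[
Z\cong Z_{\mathrm{out}}\#Y\quad\text{and}\quad Z_{\mathrm{in}}\cong(D^2\times S^2)\#Y.
\]
The first diffeomorphism is the identity near the boundary.
\end{lemma}

\begin{proof}
Let $U=D'\times\{|u|\leq1\}$, where $D'$ is a disk in the interior of $\hat D$, large enough that $U$ contains the band in its interior. The boundary of the ball $U$ meets each of the three branch surfaces in the unknot $G\cap\del U$. So the preimage of $U$ in $Z$ is bounded by a 3-sphere. Let $Y$ be the result of capping it off.

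The double cover of $U$ branched along the trivial disk $G\cap U$ is a ball. Replacing $\hat B\cap U$ by this disk therefore removes a summand~$Y$. In $Z$ this replacement produces $Z_{\mathrm{out}}$. In $Z_{\mathrm{in}}$ it produces the double cover branched along~$G$. As $G$ is isotopic to a fiber $\{z=0\}$, that cover is $D^2\times S^2$.
\end{proof}

\subsection{Identifying the summands}

The surfaces $B_{\mathrm{out}}$ and $B_{\mathrm{in}}$ need not be braided, because we have no control over the singularities of~$\varphi$. We repair this by changing the projection.

\begin{lemma}\label{T:braiding}
Let $B'$ be $B_{\mathrm{out}}$ or $B_{\mathrm{in}}$. There is an $S^2$-bundle projection $\pi'\colon D\times S^2\to D$, equal to the given one near the boundary, for which $B'$ is positively braided after a small isotopy. For $B_{\mathrm{in}}$, the disk $A$ is a section of $\pi'$ and the isotopy is supported away from~$A$.
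\end{lemma}

\begin{proof}
Consider the almost complex structures that agree with $J$ on $\ker du$ and induce the same structure as $J$ on the quotient by $\ker du$. They form an affine space. The graph $G$ is transverse to $\ker du$. So we can change $J$ within this space to a structure $J'$ for which $B'$ is holomorphic. The change is supported near the part of $B'$ that does not come from~$B$. In particular, its support lies over a compact subset of $\operatorname{int}D$, and for $B_{\mathrm{in}}$ it is disjoint from~$A$.

By (H1), applied to the projection to~$u$, the structure $J'$ is tamed by a product form. Consider a stable $J'$-curve in the class~$\Phi$. Each of its components has non-negative intersection with an unchanged fiber $\{z=\mathrm{const}\}$, and these numbers add up to zero. So each component represents a positive multiple of~$\Phi$, and the curve is irreducible. By (H2) these curves form a fibration, which includes all the unchanged fibers. We define $\pi'$ by intersecting them with the $J'$-holomorphic sphere $\{u=1\}$.

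No component of $B'$ is a fiber of~$\pi'$, since a fiber meets the components that reach the boundary. Thus the tangencies of $B'$ with the fibers are isolated. Near each of them, $B'$ is a graph over a fiber coordinate~$v$. By the local form of intersections of $J'$-curves, we can choose oriented coordinates in which this graph is $z=v^n+O(|v|^{n+1})$ with $n\geq2$. A small isotopy removes the error term near the origin without creating new tangencies. Replacing $v^n$ by $v^n-\varepsilon v$ then gives positive simple branch points, which we move into distinct fibers.

For $B_{\mathrm{in}}$, the disk $A$ is $J'$-holomorphic and has degree one, so it is a section. It is tangent to $B_{\mathrm{in}}$ wherever they meet, so it avoids the points just considered.
\end{proof}

It follows that $Z_{\mathrm{out}}$ is a genus one Lefschetz fibration with non-separating vanishing cycles, and with the same boundary fibration as~$Z$. It remains to determine~$Y$.

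\begin{lemma}\label{T:inside}
We have $Z_{\mathrm{in}}\cong(D^2\times S^2)\#k\CPbar$ for some $k\geq0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{T:braiding}, the part of $Z_{\mathrm{in}}$ over $D$ is a Lefschetz fibration of genus zero. Over $\{|u|\leq1\}$ it is the same covering as~$W$. In particular it contains $N$, $Q$ and the section~$s$, and $Z_{\mathrm{in}}$ is obtained from it by attaching a round 2-handle along~$Q$. Move the boundary of $s$ back into~$Q$. The twisting number is still one, because it depends only on the normal bundle of the section and on data along the boundary.

Each singular fiber consists of two spheres of square~$-1$. Blow down the one that misses~$s$. This gives $Z_{\mathrm{in}}=Z_0\#k\CPbar$, where $Z_0$ is $D\times S^2$ with a round 2-handle attached along~$Q$. Choose a fiber coordinate $\xi$ on this bundle for which the section is $\{\xi=0\}$.

The space of embedded circles through $0\in S^2$ is homotopy equivalent to $\R P^1$ by means of the tangent line at~$0$. This follows from the contractibility of the space of arcs in a disk with given endpoints. As the twisting number is one, we may therefore assume that the circle of $Q$ over $e^{i\theta}$ is $e^{-i\theta/2}\R\cup\{\infty\}$.

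Now use the involution $\xi\mapsto-\xi$, with quotient coordinate $y=\xi^2$. It exhibits $Z_0$ as the double cover of $\hat D\times S^2$ branched along the union of $D\times\{0,\infty\}$ and a band. With corners rounded, this surface is the sphere
\[
\big\{(z,y)=(a\,e^{i\theta},\,b\,e^{-i\theta})\big\},
\]
where $\theta$ is arbitrary and $(a,b)$ follows the path with vertices $(0,0)$, $(1,0)$, $(1,\infty)$, $(0,\infty)$. Deforming this path to the segment $a=0$ isotopes the sphere to the fiber $\{z=0\}$. Hence $Z_0\cong D^2\times S^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:star to elliptic}]
By Lemmas~\ref{T:sum} and~\ref{T:inside},
\[
(D^2\times S^2)\#Y\cong(D^2\times S^2)\#k\CPbar.
\]
Attach $S^1\times D^3$ to both sides. Every diffeomorphism of $S^1\times S^2$ extends over $S^1\times D^3$, so we get $Y\cong k\CPbar$. Thus $Z\cong Z_{\mathrm{out}}\#k\CPbar$, and we take $Z'=Z_{\mathrm{out}}$.
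\end{proof}

\section{Manifolds with genus two simple wrinkled fibrations}\label{S:classification}

We first combine the two previous sections.

\begin{proposition}\label{T:essential}
Let $X\to S^2$ be a simple wrinkled fibration of genus two on a closed 4-manifold with $b^+>1$, and suppose that $[F]\neq0$ in $H_2(X;\Q)$. If $X$ has a nonzero Seiberg--Witten invariant, then $X\cong E(n)\#k\CPbar$ with $n\geq2$ and $k\geq0$. In particular, $X$ is simply connected.
\end{proposition}

\begin{proof}
By Theorem~\ref{T:SW to star} the diagram has a star. By Theorem~\ref{T:star to elliptic}, $X=X'\#k\CPbar$, where $X'=Z'\cup\nu F$ is a relatively minimal genus one Lefschetz fibration over~$S^2$. Torus bundles over $S^2$ have $b^+\leq1$, so there is a singular fiber. The theorem of Kas and Moishezon (\cite{Moi}, see also \cite[Section~8.1]{GS}) then says that $X'\cong E(n)$. Finally, $b^+=2n-1$ gives $n\geq2$.
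\end{proof}

If the fiber is null-homologous, there is no closed form that is positive on the fibers. We get around this by closing off $Z$ in two other ways.

\begin{proposition}\label{T:inessential}
Let $X\to S^2$ be a simple wrinkled fibration of genus two, where $X$ is closed and simply connected with $b^+>1$. If $[F]=0$, then $X$ has no odd Seiberg--Witten invariant.
\end{proposition}

\begin{proof}
Since $[F]=0$, the group $H_1(Z)$ is infinite cyclic and generated by the meridian $\mu$ of~$F$. Moreover, $H_2(Z)\to H_2(X)$ is onto, so $b^+(Z)>1$.

The group $H_1(Z)$ is also the quotient of $H_1(\Sigma)$ by the classes of the curves~$\g_i$. It is therefore generated by curves in the complement of $\g_1\cup\g_2$, and these can be moved to a lower genus fiber. Choose a class $v\in H_1(F)\subset H_1(\del Z)$ with the same image in $H_1(Z)$ as~$\mu$. It is necessarily primitive. Put
\[
X_0=Z(\mu-v)\quad\text{and}\quad X_1=Z(v).
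\]
A spin$^c$ structure $\spc$ on $X=Z(\mu)$ is determined by its restriction to~$Z$, because $[F]=0$, and its Chern class vanishes on $\del Z$. So Theorem~\ref{T:MMS} gives
\begin{equation}\label{E:surgery}
\SW(\spc)\equiv\SW(Z,\mu-v)+\SW(Z,v)\pmod 2.
\end{equation}
Assume that $d(\spc)=0$. We show that both terms on the right are even.

The class $\mu-v$ is that of a section of $\del Z\to S^1$. Hence the fibration extends to a simple wrinkled fibration $X_0\to S^2$ of genus two. The new meridian is null-homologous in~$Z$, so the fiber has a dual class in~$X_0$. On the other hand, $H_1(X_0)\cong\Z$. By Proposition~\ref{T:essential}, all invariants of $X_0$ vanish.

For the second term we use the involution. On $\del Z$ it acts fiberwise as the elliptic involution, so it is affine for a suitable identification of $\del Z$ with~$T^3$. It sends $v$ to~$-v$, and thus preserves the fibration of $T^3$ by circles parallel to~$v$. It therefore extends over the disks bounded by these circles to an involution of~$X_1$. This involution has non-isolated fixed points.

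We have $H_1(X_1)=0$, and $H_2(Z)\to H_2(X_1)$ is onto because $v$ has infinite order in $H_1(Z)$. By~\eqref{E:invariant}, the invariant part of $H_2(X_1;\Q)$ is spanned by~$[F]$. But $F$ bounds a solid torus in~$X_1$. So the involution acts as $-1$ on the torsion free group $H^2(X_1)$, and Theorem~\ref{T:parity} shows that the last term of~\eqref{E:surgery} is even.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Suppose that $X$ has a fibration of genus two. By Proposition~\ref{T:inessential}, the class $[F]$ is nonzero in the torsion free group $H_2(X)$. So Proposition~\ref{T:essential} applies.

Conversely, wrinkling the singularities of the elliptic fibration on $E(n)$ and merging cusps gives a simple wrinkled fibration of genus two \cite[Example~3.7]{Beh}. Blow-ups are realized by substitutions that do not change the genus \cite[Proposition~5.2]{Beh}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{T:K3}]
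Orient the manifold so that $\sigma=-16$. Its spin structure has expected dimension zero, and its invariant is odd by~\cite{MSz}. The only manifold in Theorem~\ref{T:main} with $b^+=3$ and $\chi=24$ is $E(2)$.
\end{proof}

The least genus of a simple wrinkled fibration over $S^2$ is an invariant of smooth 4-manifolds. We can now compute it in cases where it exceeds two.

\begin{corollary}
Let $X$ be a simply connected genus two Lefschetz fibration over $S^2$ with $b^+>1$. Unless $X$ is diffeomorphic to some $E(n)\#k\CPbar$, its least genus is three. In particular, there are three homeomorphic simply connected 4-manifolds with least genera one, two and three.
\end{corollary}

\begin{proof}
Wrinkling gives a fibration of genus three on~$X$. As $X$ is symplectic \cite[Section~10.2]{GS}, it has an odd invariant, and Theorem~\ref{T:main} excludes genus two. Genus one is excluded as well, because the manifolds with $b^+>1$ in Behrens' list have vanishing invariants.

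For the last statement take $5\CP\#29\CPbar$, $E(3)$, and the genus two Lefschetz fibration given by the tenth power of the product of the twists about a chain of four curves. All three are simply connected and odd, with $\chi=36$ and $\sigma=-24$, so they are homeomorphic by Freedman's theorem. The third has a section of square~$-1$, so it is not diffeomorphic to the minimal manifold $E(3)$.
\end{proof}

\section{Concluding remarks}\label{S:remarks}

We close with the cases that our methods leave open.

\subsection{The remaining manifolds of genus two}
The parity assumption in Theorem~\ref{T:main} is used only for null-homologous fibers. For such fibers the condition $b^+>1$ is also essential to the argument, since the real moduli space behind Theorem~\ref{T:parity} has dimension zero when $b^+=1$.

\begin{problem}
Can ``odd'' be replaced by ``nonzero'' in Theorem~\ref{T:main}? Does any exotic rational surface have a diagram of genus two?
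\end{problem}

We have said nothing about the diffeomorphism types that arise from diagrams without a star. They include $S^4$ and all sum stabilizations. It would be particularly interesting to know whether every homotopy 4-sphere with a diagram of genus two is standard. Such a diagram has only four curves.

\subsection{Higher genus}
By Theorem~\ref{T:SW to star} and Remark~\ref{R:finite}, the adjunction inequality for an essential lower genus fiber can be sharp only if any two curves of the diagram intersect. The proof of Theorem~\ref{T:star to elliptic}, on the other hand, depends on the hyperelliptic involution. The following would be the natural extension.

\begin{problem}
Suppose that the diagram of a simple wrinkled fibration $X\to S^2$ of genus $g\geq3$ has a star. Is $X$ symplectic? Does it admit a Lefschetz fibration of genus $g-1$?
\end{problem}

\begin{thebibliography}{MMS}

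\bibitem[ADK]{ADK} D.~Auroux, S.~K. Donaldson and L.~Katzarkov, \emph{Singular Lefschetz pencils}, Geom. Topol. \textbf{9} (2005), 1043--1114.

\bibitem[Bar]{Bar} D.~Baraglia, \emph{Exotic embedded surfaces and involutions from Real Seiberg--Witten theory}, arXiv:2504.00281.

\bibitem[Bay]{Bay} R.~\.I. Baykur, \emph{Broken Lefschetz fibrations and smooth structures on 4-manifolds}, arXiv:1205.5439.

\bibitem[BK]{BK} R.~\.I. Baykur and S.~Kamada, \emph{Classification of broken Lefschetz fibrations with small fiber genera}, J. Math. Soc. Japan \textbf{67} (2015), 877--901.

\bibitem[Beh]{Beh} S.~Behrens, \emph{On 4-manifolds, folds and cusps}, arXiv:1205.5192.

\bibitem[FM]{FM} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[FS]{FS} R.~Fintushel and R.~J. Stern, \emph{Knots, links, and 4-manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

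\bibitem[Ful]{Ful} T.~Fuller, \emph{Hyperelliptic Lefschetz fibrations and branched covering spaces}, Pacific J. Math. \textbf{196} (2000), 369--393.

\bibitem[GS]{GS} R.~E. Gompf and A.~I. Stipsicz, \emph{4-manifolds and Kirby calculus}, Graduate Studies in Mathematics 20, Amer. Math. Soc., 1999.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem[Hay]{Hay} K.~Hayano, \emph{On genus-1 simplified broken Lefschetz fibrations}, Algebr. Geom. Topol. \textbf{11} (2011), 1267--1322.

\bibitem[HS]{HS} K.~Hayano and M.~Sato, \emph{Four-manifolds admitting hyperelliptic broken Lefschetz fibrations}, arXiv:1110.0161.

\bibitem[Lek]{Lek} Y.~Lekili, \emph{Wrinkled fibrations on near-symplectic manifolds}, Geom. Topol. \textbf{13} (2009), 277--318.

\bibitem[McD]{McD} D.~McDuff, \emph{The structure of rational and ruled symplectic 4-manifolds}, J. Amer. Math. Soc. \textbf{3} (1990), 679--712.

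\bibitem[Moi]{Moi} B.~Moishezon, \emph{Complex surfaces and connected sums of complex projective planes}, Lecture Notes in Mathematics 603, Springer, 1977.

\bibitem[MMS]{MMS} J.~W. Morgan, T.~S. Mrowka and Z.~Szab\'o, \emph{Product formulas along $T^3$ for Seiberg--Witten invariants}, Math. Res. Lett. \textbf{4} (1997), 915--929.

\bibitem[MSz]{MSz} J.~W. Morgan and Z.~Szab\'o, \emph{Homotopy K3 surfaces and mod 2 Seiberg--Witten invariants}, Math. Res. Lett. \textbf{4} (1997), 17--21.

\bibitem[Ore]{Ore} S.~Yu. Orevkov, \emph{Markov moves for quasipositive braids}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{331} (2000), 557--562.

\bibitem[Per]{Per} T.~Perutz, \emph{Lagrangian matching invariants for fibred four-manifolds. I}, Geom. Topol. \textbf{11} (2007), 759--828.

\bibitem[ST]{ST} B.~Siebert and G.~Tian, \emph{On hyperelliptic $C^\infty$-Lefschetz fibrations of four-manifolds}, Commun. Contemp. Math. \textbf{1} (1999), 255--280.

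\bibitem[Smi]{Smi} I.~Smith, \emph{Geometric monodromy and the hyperbolic disc}, Q. J. Math. \textbf{52} (2001), 217--228.

\bibitem[Tau1]{Tau1} C.~H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. \textbf{1} (1994), 809--822.

\bibitem[Tau2]{Tau2} C.~H. Taubes, \emph{Seiberg--Witten invariants and pseudo-holomorphic subvarieties for self-dual, harmonic 2-forms}, Geom. Topol. \textbf{3} (1999), 167--210.

\bibitem[TW]{TW} G.~Tian and S.~Wang, \emph{Orientability and real Seiberg--Witten invariants}, Internat. J. Math. \textbf{20} (2009), 573--604.

\bibitem[Wil1]{Wil1} J.~D. Williams, \emph{The $h$-principle for broken Lefschetz fibrations}, Geom. Topol. \textbf{14} (2010), 1015--1061.

\bibitem[Wil2]{Wil2} J.~D. Williams, \emph{Holomorphic polygons and smooth 4-manifold invariants}, arXiv:1310.2969.

\end{thebibliography}

\end{document}
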